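\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\DeclareMathOperator{\spec}{Spec}
\def\cA{{\mathcal A}}\def\cB{{\mathcal B}}\def\cD{{\mathcal D}}
\def\cG{{\mathcal G}}\def\cH{{\mathcal H}}\def\cO{{\mathcal O}}
\def\cR{{\mathcal R}}\def\cW{{\mathcal W}}\def\cX{{\mathcal X}}
\def\cY{{\mathcal Y}}
\def\MM{{\mathfrak M}}\def\PP{{\mathfrak P}}\def\UU{{\mathfrak U}}
\def\fc{{\mathfrak c}}\def\fd{{\mathfrak d}}
\def\fg{{\mathfrak g}}\def\fh{{\mathfrak h}}
\def\bP{{\mathbf P}}\def\bA{{\mathbf A}}\def\Gm{G_m}
\def\eps{\epsilon}\def\uc{^{\circ}}\def\sta{^{\ast}}

\title{Pre-deformable stable morphisms to arbitrary degenerations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
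In characteristic zero, J.~Li constructed a separated and proper stack of pre-deformable morphisms to expansions of a degeneration whose special fiber is a transversal union of two smooth varieties. We construct such a stack for every projective degeneration of smooth varieties. There is no condition on the special fiber, and the base may have any dimension and any characteristic. The stack has a perfect relative obstruction theory. The main step is a semistable reduction theorem for the target along a family of curves. Its proof does not use resolution of singularities.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

The aim of this paper is to remove the hypotheses on the special fiber and on the characteristic from J.~Li's degeneration of the moduli of stable morphisms.

Li \cite[Theorem 0.1]{Li} considers a projective family over a curve in characteristic zero, whose special fiber consists of two smooth varieties meeting transversally. He shows that stable morphisms to the general fiber have pre-deformable limits once the special fiber is allowed to expand, and he obtains a separated and proper Deligne--Mumford stack. The construction was recast by Kim \cite{Ki} and by Abramovich--Fantechi \cite{AF}. Logarithmic stable maps \cite{Ch,AC,GS,ACMW} dispense with expansions, at the cost of transversality. The work closest to ours is that of Ranganathan \cite[Theorems A and B]{Ra1}, continued with Maulik \cite{MR}. After polyhedral choices, it gives proper stacks of transversal maps to expansions of toroidal degenerations without self-intersections over $\mathbb C$.

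In all these theories the virtual class requires a logarithmically smooth family. Other families must first be replaced by a semistable model \cite{KKMS}. This is so even for the pencil spanned by a smooth hypersurface and a union of hyperplanes; see \cite[\S1.3]{Ra2}. In positive residue characteristic $p$ we know of no published general semistable reduction theorem. Resolution of singularities, for which proofs have recently been announced (see \cite{PS}), does not by itself provide one, because multiplicities can be divisible by $p$.

We fix an excellent normal domain $R$ and $0\ne t\in R$, and put $C=\spec R$. For $Y$ over $C$ we write $Y\uc$ and $Y_0$ for the loci $t\ne0$ and $t=0$. We let
$$W\subset \bP=\bP^r_C$$
be any closed subscheme such that $W\uc\to C\uc$ is smooth of pure relative dimension $n$. Nothing is assumed about $W_0$.

A {\sl base} is a normal algebraic stack $S$ of finite type over $C$ in which $S\uc$ is dense. An {\sl expansion} of $W$ over $S$ is a flat family $\cW\to S$ with geometrically reduced fibers, together with a morphism $\cW\to W\times_C S$ that is projective locally on $S$ and is an isomorphism over $S\uc$. The transversality condition is that of \cite[\S2]{Li}.

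\begin{defi}\label{pd}
Let $\cW\to T$ be flat and let $X\to T$ be a pointed nodal curve. A $T$-morphism $f:X\to\cW$ is pre-deformable if at every $x\in X$ either $\cW\to T$ is smooth at $f(x)$, or $x$ is a node and the following holds. Locally, for the smooth topology on $T$ and the \'etale topology on $X$ and $\cW$, there are an \'etale morphism $X\to\{z_1z_2=\theta\}$ and a smooth morphism $\cW\to\{u_1u_2=\tau\}$, with $\theta,\tau\in\cO_T$, such that
$$f\sta u_1=\nu_1z_1^m,\qquad f\sta u_2=\nu_2z_2^m,\qquad \nu_1\nu_2\in\cO_T^\times$$
for an integer $m\geq1$ and units $\nu_1,\nu_2$.
\end{defi}

Abramovich, Marcus and Wise \cite[\S2]{AMW} describe Li's stack as follows. Each of Li's expansions $\cW$ is smooth over an Artin stack $\cB$ whose general fiber is a point. One first forms the stack of pre-deformable curves in $\cB$. Li's stack is then open in the stack of their lifts to $\cW$. Ranganathan's extension has the same form, and so does ours. We write $\Gamma=(b,g,k)$ for the degree, the genus and the number of marked points, and $\MM_{g,k}$ for the stack of pre-stable curves.

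\begin{theo}\label{main}
For every $W$ and $\Gamma$ there is a base $\PP$, with $\PP\uc$ open in $\MM_{g,k}\times C\uc$, and a diagram over $\PP$
$$\cX\longrightarrow\cB\longleftarrow\cW .$$
Here $\cX$ is a pointed nodal curve extending the universal one, $\cW$ is an expansion of $W$, $\cB$ is a flat algebraic stack with $\cB\uc=\PP\uc$, and $\cW\to\cB$ is smooth. They have the following properties.
\begin{enumerate}
\item For every $T\to\PP$, every lift $f:\cX_T\to\cW_T$ of $\cX_T\to\cB_T$ is pre-deformable.
\item The stable lifts of degree $b$ (Definition \ref{stable}) form an open substack $\MM(W,\Gamma)$ of the stack of all lifts. It is separated and proper over $C$, with finite diagonal, and it is Deligne--Mumford if $\mathbb Q\subset R$. Over $C\uc$ it is the stack of stable morphisms to $W\uc$ of type $\Gamma$.
\item $\MM(W,\Gamma)\to\PP$ has a perfect obstruction theory $(R\pi_*f\sta T_{\cW/\cB})^\vee$, where $\pi$ is the universal curve. Over $C\uc$ it is the usual one.
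\end{enumerate}
\end{theo}

If $C$ has dimension one, then $\PP$ is flat over $C$. The Deligne--Mumford property cannot hold in general, since in characteristic $p$ the stable morphism $z\mapsto z^p$ has infinitesimal automorphisms. Like the stacks of \cite{Ra1}, ours depends on choices. Section \ref{comments} lists the features of Li's construction that we do not recover.

The geometric content of Theorem \ref{main} is the following statement. The terms are explained in \S\ref{conv}.

\begin{theo}\label{ss}
Let $X$ be a curve over a base $S$, and let $f:X\uc\to W\uc$ be a $C$-morphism. After modifying $S$ and $X$, there is an expansion $\cW$ of $W$ over $S$ such that $f$ extends to a pre-deformable morphism $X\to\cW$.
\end{theo}

In particular, the target has at worst double normal crossings near all the limit curves. In characteristic zero, statements of this kind can be reached after base change by combining semistable reduction with \cite{Ra1}. The main new case is that of positive residue characteristic.

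We now describe the method. Take $\eps=t^N$ with $N$ large. Inside any ball of radius $|\eps|$ in $\bP$, the reduction of $W\uc$ is a linear space. These balls are the points of an Artin stack $\cH$, and a blow-up of $W$ turns out to be smooth over a blow-up of $\cH$. This replaces the Artin fan of a toroidal degeneration. The groupoid defining $\cH$ is the dilatation of the diagonal used by Abbes and Saito \cite{AS}, an algebraic form of Connes' tangent groupoid.

Next, following Tevelev's construction of tropical compactifications \cite{Te}, we blow up $\cH$ until the curve becomes flat over it. The curve then meets only a one-dimensional amount of geometry, which we resolve by blowing up a finite tree of balls, as in Fulton--MacPherson degenerations \cite{FM}. Two lemmas control the tree. The first finds finitely many centers that account for all singularities. Its idea is close to the finiteness of forward-branching points of Hrushovski and Loeser \cite{HL}. The second shows that between two consecutive radii one sees only a double point. It rests on the properness of the stack of branchvarieties \cite{AK}, and it requires no separability assumption.

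Section 1 constructs $\cH$ and the fan of $W$. Section 2 constructs the expansions. Section 3 proves pre-deformability in families, and Section 4 constructs the moduli stack.

\subsection{Conventions}\label{conv}

Products are taken over $C$.

\begin{description}
\item[Modifications] A modification is a proper morphism of bases $S'\to S$ with finite diagonal that is an isomorphism over $S\uc$.

\item[Blow-ups] A coherent ideal is {\sl admissible} if it contains a power of $t$. All blow-ups are normalized.

\item[Curves] A curve over a base $S$ is a pointed nodal curve $X\to S$ with connected fibers and smooth generic fibers. Its total space is again a base. To {\sl modify $S$ and $X$} is to pass to a modification $S'\to S$ and a curve $X'\to X_{S'}$ that is unchanged over $S\uc$. We then pull back all data without changing notation.

\item[Test points] Take an excellent discrete valuation ring over $R$ in which $t$ is a non-zero non-unit. Let $F$ be an algebraic closure of its fraction field, $V\subset F$ a valuation ring dominating it, and $\kappa$ the residue field of $V$. A test point of $S$ is a morphism $s:\spec V\to S$. Its {\sl center} is the image of the closed point. It is {\sl generic} if $\spec F$ maps to a generic point of $S$. Test points lift uniquely through modifications. For an admissible ideal $I$, we write $|I|(s)$ for the absolute value of a generator of $IV$.
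\end{description}

An excellent normal local domain that is not a field is the intersection of the excellent discrete valuation rings of its fraction field that dominate it. These rings also detect integral closure. This gives three facts about a base.
\begin{enumerate}
\item[(T1)] Every point of $S_0$ is the center of a generic test point.
\item[(T2)] The blow-up of a product of admissible ideals depends only on the set of functions $|I|$ that its factors define on generic test points.
\item[(T3)] A rational function of absolute value $1$ at all generic test points centered at $y\in S_0$ is a unit at $y$.
\end{enumerate}

Let $X$ be a curve and $s$ a generic test point. The points of $X_s(V)$ centered at a given smooth point form an open disc, and those centered at a given node form an open annulus \cite{BL}. If $I$ is an invertible admissible ideal on $X_s$, then $|I|$ is constant over the smooth locus of each component of $X_\kappa$, and is a monomial in $|z|$ on each annulus with coordinate $z$.

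\section{The fan of a degeneration}

\subsection{The stack of balls}

Fix $N\geq1$ and put $\eps=t^N$. Let $\cD$ be the ideal on $\bP\times\bP$ generated by $\eps$ and the ideal of the diagonal. Let $\cG$ be the open part of its blow-up on which $\eps$ generates $\cD$. A morphism to $\cG$ from a scheme without $t$-torsion is a pair of morphisms to $\bP$ that agree modulo $\eps$. Over a standard chart $\bA^r\times\bA^r$ we have $\cG=\{(y,y+\eps a)\}$, with coordinates $y$ and $a$, and these charts cover $\cG_0$. So $\cG\rightrightarrows\bP$ is a smooth groupoid. We put
$$\cH=[\bP/\cG].$$
This stack is smooth over $C$, has affine diagonal, and satisfies $\cH\uc=C\uc$.

The two projections of $\cG$ agree modulo $\eps$, so there is a morphism $\cH\otimes R/\eps\to\bP$. Hence $\cD$ descends to $\cH\times\cH$, and the diagonal of $\cH$ is an open substack of the blow-up of $\cD$.

We have $\cH(V)=\bP(V/\eps)$. The function $d(p,p')=|\cD|(p,p')$ is the usual ultrametric distance, truncated below at $|\eps|$. For $w\in\cH(V)$ and $c\in V$ with $\rho=|c|\geq|\eps|$, define
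$$B(w,\rho)=\{p: d(w,p)\leq\rho\},\qquad I_{B(w,\rho)}=\cD|_{w\times\cH}+(c).$$
In affine coordinates $y=(y_1,\dots,y_r)$ centered at a lift of $w$, this ideal is $(y,c)$.

For an admissible ideal $I$ on $S\times\cH$, we write $\cB(I)$ for its blow-up. The blow-up of $I$ on $S\times\bP$ is $\cB(I)\times_\cH\bP$, which is a smooth cover of $\cB(I)$.

\subsection{Flattening}

We use three known results. In (b) and (c), projectivity is required only locally on $S$.

\begin{lemm}\label{flat}
Let $S$ be a base.
\begin{enumerate}
\item[(a)] Let $Y\to S$ be proper, representable, and flat over $S\uc$. There is an admissible blow-up $S'\to S$ such that the closure of $Y\uc$ in $Y_{S'}$ is flat over $S'$. In particular, every representable modification of $S$ is dominated by an admissible blow-up.
\item[(b)] Let $Q\to S\times\cH$ be projective and an isomorphism over $S\uc$. There is a modification $S'\to S$ such that the normalized closure of $Q\uc$ in $Q_{S'}$ is flat over $S'$, with geometrically reduced fibers.
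\item[(c)] Let $X$ be a curve over $S$, and let $Q\to X$ be projective and an isomorphism over $S\uc$. After modifying $S$ and $X$, the inverse of this isomorphism extends to a family of stable morphisms $X\to Q$.
\end{enumerate}
\end{lemm}

\begin{proof}
Part (a) is Rydh's flatification of proper morphisms \cite{Ry}; for the last assertion see also Theorem 3.1 there. It is functorial for smooth base change and applies to noetherian algebraic stacks.

For (b), embed $Q\times_\cH\bP$ in a projective space, locally on $S$. Consider flat families of geometrically reduced schemes finite over this projective space, with fixed Hilbert polynomial and degree sequence. Over any noetherian base they form a proper stack with finite diagonal \cite[Theorem 0.4]{AK}. Factoring through $Q\times_\cH\bP$ is a closed condition. The identity of $\bP\times S\uc$ embeds $S\uc$ in this stack. The normalization of its closure does not depend on the projective embedding, so these normalizations glue to a modification $S'$. The universal family over $S'$ is flat over a normal base, has reduced fibers, and is smooth over $S\uc$. It is therefore normal, and so it is the normalized closure in question.

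Part (c) is proved in the same way, using the stack of stable morphisms to $Q$. This stack is proper with finite diagonal over any base \cite[Theorem 2.8]{AO}.
\end{proof}

The normality argument shows that the family in (b) commutes with base change to any normal $T$ with $T\uc$ dense, including $T=\spec V$. Thus, if $Q$ is the blow-up of an ideal, its fiber over $T$ is the blow-up of the pulled back ideal.

\begin{lemm}\label{tev}
Let $Y\to S$ be proper, representable, and flat over $S\uc$, and let $f:Y\to\cH$ be a morphism. There is an admissible ideal $I$ on $S\times\cH$ such that the closure of $Y\uc$ in $Y\times_{S\times\cH}\cB(I)$ is flat over $\cB(I)$.
\end{lemm}

\begin{proof}
Pull back the blow-up of $\cD$ along $f\times1:Y\times\cH\to\cH\times\cH$. The result $\overline Y$ is proper and representable over $S\times\cH$. The graph of $f$ is the pull-back of the diagonal, so it identifies $Y$ with an open substack of $\overline Y$, and $\overline Y\uc=Y\uc$. Now apply Lemma \ref{flat}(a) to $\overline Y\to S\times\cH$.
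\end{proof}

\subsection{Construction of the fan}

Apply Lemma \ref{tev} to $W\to\cH$ over $S=C$. We obtain a blow-up $\cA\to\cH$, a projective morphism $W'\to W$ that is an isomorphism over $C\uc$, and a flat morphism $W'\to\cA$.

\begin{prop}\label{fan}
For $N$ large, $W'\to\cA$ is smooth, and its non-empty geometric fibers over $\cA_0$ are affine spaces.
\end{prop}

\begin{proof}
Choose equations for $W$ in each standard chart. Since $W\uc$ is smooth, there is an $N_0$ such that in each chart $t^{N_0}$ lies in the ideal generated by the equations and their Jacobian minors of size $r-n$. We take $N>N_0$.

Every point of $W'_0$ is the center of a test point $w$. The fiber of $W'\to\cA$ over the image of $w$ is flat over $V$, so it is the closure of $W_F$ in $\bP\times_\cH\spec V$. The special fiber of this scheme lies in the affine space with coordinates $a$, where $y=w+\eps a$.

Choose $r-n$ equations $h$ and a Jacobian minor for them, with the largest possible absolute value at $w$. Let $U$ be the inverse of the corresponding matrix. Its entries have absolute value at most $|t|^{-N_0}$. By Cramer's rule, $U\,dh(w)$ is integral, and it contains an identity block. We have
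$$\eps^{-1}Uh(w+\eps a)=U\,dh(w)\,a+\eps\,Uq(a)$$
with $q$ integral. These equations reduce to $r-n$ independent linear forms. The special fiber of the closure of $W_F$ is non-empty, has dimension $n$, and is a closed subscheme of the linear space they define. Hence it equals that linear space.
\end{proof}

From now on $N$ is fixed so that Proposition \ref{fan} holds.

\section{Construction of the expansions}

We call a flat stack over $V$ {\sl semistable} at a $\kappa$-point if a smooth neighborhood of the point has a smooth morphism to $\{u_1u_2=c\}\subset\bA^2_V$ for some $c\ne0$. This includes the smooth points. The purpose of this section is to prove the following theorem.

\begin{theo}\label{core}
Let $X$ be a curve over a base $S$, let $f:X\to\cH$ be a morphism, and let $I_0$ be an admissible ideal on $S\times\cH$. After modifying $S$ and $X$, there are a morphism $\cB\to S\times\cH$ and a lift $X\to\cB$ of $f$ with the following properties.
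\begin{enumerate}
\item $\cB\to S\times\cH$ is projective locally on $S$ and is an isomorphism over $S\uc$. The stack $\cB$ is normal, and flat over $S$ with geometrically reduced fibers. The ideal $I_0\cO_\cB$ is invertible.
\item For every generic test point $s$, the stack $\cB_s$ is semistable at the image of every $\kappa$-point of $X_s$. It is smooth at the image of every smooth point of $X_s$.
\end{enumerate}
\end{theo}

Let $I_1$ be the ideal given by Lemma \ref{tev} for $f$, and put $I=I_0I_1$. For a morphism $\cB'\to\cB(I_1)$, we denote by
\begin{equation}\label{cover}
X[\cB']\longrightarrow\cB'
\end{equation}
the pull-back of the flat family in that lemma. This notation always refers to the original curve. Every test point of $X$ lifts to $X[\cB(I_1)]$, by properness.

\subsection{The ball of a component}\label{ball}

Knudsen's stabilization \cite[\S2]{Kn} of the diagonal is a nodal curve $X^+\to X$, with a morphism to $X\times_SX$ and a section in its smooth locus. Its fiber over $x\in X_s(V)$ is $X_s$ if $x$ is centered at a smooth point. If $x$ lies in the annulus of a node, the fiber is $X_s$ with one component inserted at the radius $|z(x)|$. In both cases we write $v(x)$ for the component on which $x$ is centered.

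Pull $\cD$ back to $X^+$ by $f\times f$, and expand its local generators in a parameter along the section. The coefficients generate an admissible ideal $\fd$ on $X$, which does not depend on the generators or on the parameter. We call $\fd$ the {\sl radius ideal} of $X$, and we put $\delta(x)=|\fd|(x)$.

Let $s$ be generic. Take a small affine neighborhood $U$ of the center of $x$ in the smooth locus of $v(x)$. On the formal neighborhood of $U$, lift $f$ modulo $\eps$ to affine coordinate functions $y$, translated so that $y(x)=0$. Let $\|y\|$ be their supremum norm, and write $y=\sum_{i\geq1}a_iz^i$ on the residue disc of $x$. If $y\ne0$ and $|c|=\|y\|$, then the reduction of $y/c$ is non-constant on the irreducible curve $U$. Hence
\begin{equation}\label{rad}
\|y\|=\max_i|a_i|,\qquad \delta(x)=\max(|\eps|,\|y\|).
\end{equation}
It also follows that $B(f(x),\delta(x))$ is the smallest ball containing the images of all points centered in any given non-empty open subset of $U$. So this ball depends only on the component $v=v(x)$, and not on $x$ or on the model of the curve. We denote it by $B_v$ and put
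$$d_v(p)=|I_{B_v}|(p)=\max\bigl(\delta(x),d(f(x),p)\bigr).$$
For $p$ in the same affine chart, $d_v(p)=\max(|\eps|,\|y-p\|)$.

\subsection{Singular balls}

Let $A=\spec R[\lambda,\lambda']/(\lambda\lambda'-\eps)$, on which $\Gm$ acts with weights $1$ and $-1$. Put
$$\Sigma=X\times[A/\Gm].$$
This is a base. Its test points are the triples $(s,x,\rho)$ with $x\in X_s(V)$ and $|\eps|\leq\rho=|\lambda|\leq1$. On $\Sigma\times\cH$ consider the ideal
$$J=I\cdot\bigl((f\times1)\sta\cD+(\lambda)\bigr).$$
At $(s,x,\rho)$ it becomes $I_sI_B$, where $B=B(f(x),\rho)$.

By Lemma \ref{flat}(b) there is a modification $\Sigma'\to\Sigma$ over which $\cB(J)$ is flat with geometrically reduced fibers. We may assume that $f\sta I$ is invertible on $\Sigma'$. Then $f$ lifts to a section of $\cB(J)\to\Sigma'$. Let $Z\subset\Sigma'_0$ be the closed set where this section meets the non-smooth locus. We call $(s,x,\rho)$ {\sl singular} if it is centered in $Z$. Equivalently, $\cB(I_sI_B)$ is not smooth at the center of $f(x)$.

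Let $\Sigma'\to\overline\Sigma\to\Sigma$ be the relative coarse moduli space \cite[\S3]{AOV}. The first arrow is a proper, quasi-finite homeomorphism, and the second is a representable modification. By Lemma \ref{flat}(a), the blow-up of some admissible ideal $\fh$ on $\Sigma$ dominates $\overline\Sigma$. On this blow-up take the ideal of the closed set corresponding to $Z$, multiply it by $\fh$, and let $\fg$ be its direct image on $\Sigma$. After replacing $\fh$ by a power, the product is generated by $\fg$. Therefore
\begin{equation}\label{sing}
(s,x,\rho)\ \text{is singular}\iff|\fg|(s,x,\rho)<|\fh|(s,x,\rho).
\end{equation}
Ideals on $\Sigma$ are homogeneous ideals on $X\times A$. So there are finite sums
$$\fg=\sum_l\fg_l\lambda_l,\qquad\fh=\sum_l\fh_l\lambda_l,$$
where $\fg_l,\fh_l$ are admissible ideals on $X$, and where $\lambda_l=\lambda^l$ for $l\geq0$ and $\lambda_l=(\lambda')^{-l}$ for $l<0$. In particular, whether $(s,x,\rho)$ is singular depends only on $\rho$ and on the numbers $|\fg_l|(x)$ and $|\fh_l|(x)$.

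\begin{lemm}\label{finite}
Fix $s$ and $\rho$. If $\rho=|\eps|$, no triple $(s,x,\rho)$ is singular. If $\rho>|\eps|$, there is no infinite set of points $x$ with $(s,x,\rho)$ singular whose images under $f$ have mutual distance $\rho$.
\end{lemm}

\begin{proof}
Suppose $\rho=|\eps|$. The chart of the blow-up of $I_B$ with coordinates $y/\eps$ maps to $\cH$ through $\spec V$. So $I_s$ is principal on this smooth chart.

Suppose $\rho=|c|>|\eps|$. The points of such a set all define the same ball $B$. Put $\cB'=\cB(I_sI_B)$. Its special fiber is reduced, so the non-smooth locus is nowhere dense in that fiber. Since (\ref{cover}) is flat, the preimage of this locus in the curve $X[\cB']_\kappa$ is finite. Hence two of our points have the same center in $X[\cB']$.

The reduction of $y/c$ is $\cG$-invariant, because $|\eps/c|<1$. So it descends to an open part of $\cB'_\kappa$, and takes the same value at the two points. Their distance is thus less than $\rho$. For $\rho=1$, use the morphism $\cH_\kappa\to\bP$ in place of $y/c$.
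\end{proof}

By Lemma \ref{flat}(c), after modifying $S$ we can choose curves
$$X^2\longrightarrow X^1\longrightarrow X$$
such that all $\fg_l$ and $\fh_l$ are invertible on $X^1$, and the radius ideal of $X^1$ is invertible on $X^2$.

\begin{lemm}\label{centers}
If $s$ is generic and $(s,x,\rho)$ is singular, then $d_v(f(x))<\rho$ for some component $v$ of $X^2_\kappa$.
\end{lemm}

\begin{proof}
We use the notation of \S\ref{ball} for the curve $X^1$. By Lemma \ref{finite}, $\rho>|\eps|$. The functions $|\fg_l|$ and $|\fh_l|$ are constant over $U$. So $(s,x',\rho)$ is singular for every $x'$ centered in $U$.

We claim that $\delta(x)<\rho$. Let $|c|=\rho$. If $\|y\|=\rho$, then $y/c$ has non-constant reduction on $U$. If $\|y\|>\rho$, then by (\ref{rad}) there is a closed disc $|z|\leq\varrho<1$ with $\max_i|a_i|\varrho^i=\rho$, and $y/c$ has non-constant reduction on this disc. In both cases we find infinitely many $x'$ whose images have mutual distance $\rho$. This contradicts Lemma \ref{finite} and proves the claim.

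If $x$ is centered at a smooth point of $X^1$, we can now take $v=v(x)$. Otherwise $x$ lies in the annulus of a node. Lift $f$ there to a Laurent series $y=\sum_{i\in\mathbb Z}a_iz^i$. On the circle $|z|=\varrho$, the function $\delta$ takes the value
$$\delta(\varrho)=\max\bigl(|\eps|,\ \max_{i\ne0}|a_i|\varrho^i\bigr),$$
and the image of this circle lies in $B(a_0,\delta(\varrho))$. If a component $v$ of $X^2_\kappa$ corresponds to the radius $\varrho$, then $d_v(a_0)=\delta(\varrho)$. By continuity of the Gauss norms, this includes the components at the two ends of the annulus.

Between two consecutive such radii $\delta$ is a monomial, by the choice of $X^2$, and hence is monotone. So one of these components satisfies $d_v(a_0)\leq\delta(x)$. As $d(a_0,f(x))\leq\delta(x)$, we get $d_v(f(x))\leq\delta(x)<\rho$.
\end{proof}

\subsection{Shells}

We need a variant of the purity lemma of \cite{AV}.

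\begin{lemm}\label{purity}
Let $O$ be a henselian regular local ring of dimension two, with punctured spectrum $U$. Let $\cY\to\spec O$ be proper and quasi-finite, with finite diagonal. Then every section over $U$ extends to $\spec O$.
\end{lemm}

\begin{proof}
Choose a quasi-finite flat cover of $\cY$ by an affine scheme \cite[\S3]{KM}. Let $Y_1$ be its open and closed part that is finite over $O$ and contains the closed fiber. Then $Y_1\to\cY$ is finite and flat, and it is surjective because $\cY$ is proper. The scheme $Y_2=Y_1\times_\cY Y_1$ is affine.

The section gives a finite flat cover $T_U\to U$ and a morphism of groupoids from $T_U\times_UT_U\rightrightarrows T_U$ to $Y_2\rightrightarrows Y_1$. Reflexive $O$-modules are free, so $T_U$ extends to a finite flat cover $T$ of $\spec O$. The fiber powers of $T$ have depth two at their closed points. Hence the morphism of groupoids extends, and it defines the required section.
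\end{proof}

\begin{lemm}\label{shell}
Fix $s$ and $x$, put $w=f(x)$, and let $|\eps|\leq\rho_1<\rho_2\leq1$ lie in $|F^\times|$. Suppose that a single term $|\fh_l|(x)\,|\lambda_l|$ is maximal for all $|\lambda|\in[\rho_1,\rho_2]$. Let $x'\in X_s(V)$ satisfy $\rho_1<d(w,f(x'))<\rho_2$. Then $\cB(I_sI_{B(w,\rho_1)}I_{B(w,\rho_2)})$ is semistable at the center of $f(x')$.
\end{lemm}

\begin{proof}
We will present a neighborhood of this point as the quotient by $\Gm$ of a family of balls of varying radius.

{\sl Step 1: the family.} Choose an excellent discrete valuation ring $R'\subset V$ over which the following are defined: $s$, $x$, a lift of $w$ to $\bP$, and the lifts of the two triples $(s,x,\rho_i)$ to $\Sigma'$. Let $\gamma$ be a uniformizer. Choose $c_i\in R'$ with $|c_i|=\rho_i$ and $c_1=c_2\gamma^q$. The scheme
$$A'=\spec R'[\alpha,\beta]/(\alpha\beta-\gamma)$$
is regular. Let $o$ be the point $\alpha=\beta=0$. We map $A'$ to $\Sigma$ using the constant point $x$ and
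$$\lambda=c_2\alpha^q,\qquad\lambda'=(\eps/c_1)\beta^q.$$
By hypothesis, one of the monomials generating $\fh\cO_{A'}$ divides the others. So $A'$ maps to $\overline\Sigma$.

On the open sets $\alpha\ne0$ and $\beta\ne0$, the morphism to $\Sigma$ factors through the $R'$-points $(s,x,\rho_2)$ and $(s,x,\rho_1)$. Hence it lifts to $\Sigma'$ on $A'-o$. By Lemma \ref{purity} it also lifts on the henselization at $o$. It follows that the blow-up $\tilde\cB$ of $J$ on $A'\times\cH$ is flat over $A'$, with geometrically reduced fibers. Put $\tilde P=\tilde\cB\times_\cH\bP$.

Let $\Gm$ act on $\alpha,\beta$ with weights $1,-1$, and trivially on $\bP$. The ideal $J=I_s\cdot(y,\lambda)$ is homogeneous. So $\Gm$ acts on $\tilde P$, on $\tilde\cB$ and on $X[\tilde\cB]$, and its action on $\tilde P$ commutes with that of $\cG$.

{\sl Step 2: the quotient.} Lift $f(x')$ to $p\in\bP(V)$. We may assume that $|y_1(p)|$ is the largest of the $|y_j(p)|$. Then $p$ is centered in the chart
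\begin{equation}\label{E}
E=\spec R'[\eta,\eta',y_2/y_1,\dots,y_r/y_1]/(\eta\eta'-\gamma^q),\qquad \eta=y_1/c_2,\quad\eta'=c_1/y_1,
\end{equation}
of the blow-up of the two balls, at a point where $\eta=\eta'=0$. Put $\xi=y/\lambda$, and let $\tilde E$ be the open set $\xi_1\ne0$ in $A'\times\bA^r_\xi$. The coordinates $\xi_j$ have weight $-q$. The invariants on $\tilde E$ are generated by $\alpha^q\xi_1=\eta$, $\beta^q/\xi_1=\eta'$ and the $\xi_j/\xi_1$. So $E=\tilde E/\Gm$, and all stabilizers are contained in $\mu_q$.

Let $Y$ and $\tilde Y$ be the blow-ups of $I_s$ on $E$ and $\tilde E$. Then $\tilde Y$ is open in $\tilde P$. The ideal $I_s$ is generated by invariants, and taking the weight zero part commutes with forming the Rees algebra and its integral closure. Hence $Y=\tilde Y/\Gm$. By Step 1, $\tilde Y$ remains normal after extending $R'$ to $V$, and therefore so does $Y$.

It remains to prove that $Y_V$ is semistable at the center $p_0$ of $p$. Choose $\tilde p\in\tilde Y(\kappa)$ above $p_0$. It lies over $o$. Let $\mu_e$ be its stabilizer.

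{\sl Step 3: $\tilde p$ is a general point of its fiber.} Let $\tilde P_o$ be the geometric fiber over $o$. Let $\Omega\subset\tilde P_o$ be the union of the singular locus and the topological boundaries of the fixed loci of the subgroups of $\mu_q$. Since $\tilde P_o$ is reduced, $\Omega$ is closed and nowhere dense. It is invariant under $\cG$ and $\Gm$, so it descends to $\tilde\cB_o$. By flatness of (\ref{cover}), its preimage in the curve $X[\tilde\cB]_o$ is finite. Being $\Gm$-invariant, this preimage consists of fixed points.

The groupoid $\cG$ changes $\xi$ by multiples of $\eps/\lambda=\lambda'$, which vanishes at $o$. So $\xi$ descends to an invariant open part of $\tilde\cB_o$. As it has non-zero weight, it vanishes at every fixed point of $X[\tilde\cB]_o$ in its domain.

The image of $\tilde p$ in $\cB(I_1)$ is the center of $f(x')$. Hence the image of $\tilde p$ in $\tilde\cB_o$ lifts to $X[\tilde\cB]_o$. Since $\xi_1(\tilde p)\ne0$, we conclude that $\tilde p\notin\Omega$. Thus $\tilde Y\to A'$ is smooth at $\tilde p$, and $\mu_e$ acts trivially on the fiber near $\tilde p$.

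{\sl Step 4: a slice.} Extend scalars, keeping the element $\gamma$, so that $\tilde p$ is rational. Its orbit is $\Gm/\mu_e$, and it is closed in an invariant affine neighborhood. So there is a homogeneous function $\zeta$ of weight $e$ with $\zeta(\tilde p)=1$. Put $T=\{\zeta=1\}$. Near $p_0$ we have $Y=T/\mu_e$.

By Step 3, the fiber $\tilde Y_o$ is $(\Gm/\mu_e)\times T_o$ near the orbit. So $T\to A'$ is smooth at $\tilde p$, and $\mu_e$ acts trivially on $T_o$ there. Since $\mu_e$ is linearly reductive, local coordinates on $T_o$ lift to invariant functions $\zeta_2,\dots,\zeta_r$. Then
$$\hat\cO_{T,\tilde p}=\hat\cO_{A',o}[\![\zeta_2,\dots,\zeta_r]\!].$$
Taking invariants, we see that $(\alpha^e,\beta^e):T/\mu_e\to\{u_1u_2=\gamma^e\}$ is smooth at $p_0$.
\end{proof}

\subsection{Proof of Theorem \ref{core}}

{\sl The centers.} Locally in the smooth topology of $S$, choose finitely many sections $\sigma_i$ of the smooth locus of $X^2$ that meet every component of every geometric fiber. Let $\fd_2$ be the radius ideal of $X^2$, and put
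$$w_i=f\circ\sigma_i,\qquad K_i=(w_i\times1)\sta\cD+\sigma_i\sta\fd_2 .$$
At a generic test point, $K_i$ is the ideal of the ball $B(w_i,\delta_i)$ of the component met by $\sigma_i$. We write $d_i=|K_i|$.

Two sections that meet the same component of one geometric fiber do so in all nearby fibers \cite[15.6.5]{EGA}. So the set of functions $d_i$ is locally independent of the choice of sections. By (T2), the blow-ups of $f\sta(I\prod K_i)$ on $X^2$ glue. Lemma \ref{flat}(c) then gives a curve $X^3\to X^2$ on which $f\sta I$ and all $f\sta K_i$ are invertible. Choose local sections $\sigma'_j$ of $X^3$ in the same way.

{\sl The radii.} Let $\cR$ be the following finite set of functions of a generic test point:
\begin{enumerate}
\item[(i)] the constant $1$;
\item[(ii)] the numbers $d_i(f\circ\sigma'_j)$;
\item[(iii)] for each $i$ and each $l\ne l'$, the positive value of $|\lambda|$ at which $|\fh_l|(\sigma_i)|\lambda_l|=|\fh_{l'}|(\sigma_i)|\lambda_{l'}|$, where $|\lambda'|=|\eps|/|\lambda|$.
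\end{enumerate}
They depend only on the components met by the sections. Every component of $X^2_\kappa$ appears in $X^3_\kappa$. So (ii) includes the numbers
$$\delta_{ij}=\max\bigl(\delta_i,\delta_j,d(w_i,w_j)\bigr),$$
and in particular $\delta_i=\delta_{ii}$.

Each element of $\cR$ has the form $(|\fc|/|\fc'|)^{1/m}$, for admissible ideals $\fc,\fc'$ on a chart of $S$. We blow up $S\times\cH$ along the product of $I$ and all the ideals $\fc'K_i^m+\fc$. By (T2), these local blow-ups glue. Applying Lemma \ref{flat}(b), we obtain a stack $\cB$ satisfying (1). Applying Lemma \ref{flat}(c) to $X^3\times_{S\times\cH}\cB\to X^3$, we obtain a curve $X^4\to\cB$. We prove (2) for this curve.

Fix a generic test point $s$. Then $\cB_s$ is the blow-up of $I_s$ and of the balls
\begin{equation}\label{tree}
B(w_i,\rho),\qquad\rho\in\cR,\quad\delta_i\leq\rho\leq1.
\end{equation}
Let $x\in X_s(V)$ and $p=f(x)$. Put $\rho(x)=\min_jd_j(p)$, and let $i$ be an index where the minimum is attained.

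{\sl Case 1: $\rho(x)\in\cR$.} The ball $B=B(p,\rho(x))$ is one of (\ref{tree}). Let $|c|=\rho(x)$, and take coordinates $y=c\xi$ centered at a lift of $p$. Since $d_j(p)\geq|c|$, each $K_j$ is generated by a constant near the point $\xi=0$ of the special fiber. So all the ideals of (\ref{tree}) are principal there, and $\cB_s$ agrees with $\cB(I_sI_B)$ near the center of $p$. By Lemma \ref{centers}, the triple $(s,x,\rho(x))$ is not singular. Hence $\cB_s$ is smooth at the center of $p$.

{\sl Case 2: $\rho(x)\notin\cR$.} Let $\rho_1<\rho(x)<\rho_2$ be the adjacent elements of $\cR$. Then $\delta_i\leq\rho_1$, $\rho_2\leq1$ and $d(w_i,p)=\rho(x)$. Consider the chart (\ref{E}) for $w=w_i$, near the center of $p$. As $\delta_{ij}\in\cR$, there are two possibilities for each $j$:
\begin{equation}\label{alt}
\begin{array}{ll}
\delta_{ij}\leq\rho_1, &\text{and then } K_j=(y_1);\\
\delta_{ij}\geq\rho_2, &\text{and then $K_j$ is generated by a constant.}
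\end{array}
\end{equation}
Moreover $(y_1,c)$ is principal whenever $|c|\leq\rho_1$ or $|c|\geq\rho_2$. So all the ideals of (\ref{tree}) are principal there. Thus $\cB_s$ agrees with $\cB(I_sI_{B(w_i,\rho_1)}I_{B(w_i,\rho_2)})$ near the center of $p$. By (iii), Lemma \ref{shell} applies to $\sigma_i$ and $[\rho_1,\rho_2]$. Hence $\cB_s$ is semistable at the center of $p$.

Every $\kappa$-point of $X^4_s$ is the center of some $x$. This proves the first assertion of (2). For the second, it suffices to show that Case 1 holds whenever $x$ is centered at a smooth point of $X^4_s$.

On the annulus of each node of $X^3_s$, the functions $d_j\circ f$ are monomials. Insert a component at every radius at which a non-constant one among them takes a value in $\cR$. On the resulting nodal model, $I_s$ and all the ideals of (\ref{tree}) are invertible, so this model maps to $\cB_s$. By uniqueness of stable limits, $X^4_s$ is obtained from it by contracting some of the inserted components.

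So there are two possibilities for $x$. It may be centered at a smooth point of $X^3_s$, and then $\rho(x)\in\cR$ by (ii). Otherwise it lies on the circle of an inserted component. Suppose Case 2 held for such an $x$. By (\ref{alt}), each $d_j\circ f$ would either take the value $\rho(x)\notin\cR$ on this circle, or be constant on the nearby circles. Then no component would have been inserted there. This contradiction completes the proof of Theorem \ref{core}. \qed

\section{Pre-deformable morphisms}

Theorem \ref{core} describes the expansions over test points. We now deduce the local equations of Definition \ref{pd} over an arbitrary scheme.

\begin{prop}\label{predef}
Let $X\to\cB$ over $S$ satisfy the conclusion of Theorem \ref{core}. Let $\cW$ be an expansion of $W$ over $S$, with a smooth $S$-morphism $\cW\to\cB$. Then for every $T\to S$, every lift $X_T\to\cW_T$ of $X_T\to\cB_T$ is pre-deformable.
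\end{prop}

\begin{proof}
We may assume that $S$ is a scheme. Put $\tilde X=X\times_\cB\cW$. It is smooth over $X$, and hence normal. A lift is a section of $\tilde X_T\to X_T$, so it suffices to establish the required equations on $\tilde X$. Let $\tilde x\in\tilde X$ be a point at whose image $p$ the family $\cW\to S$ is not smooth. By (T1) and Theorem \ref{core}, $\tilde x$ lies over a node of $X$.

{\sl The chart on $\cW$.} Let $s$ be a generic test point, and consider a $\kappa$-point of $\cW_s$ above $p$. Some smooth neighborhood of it has a smooth morphism to $\{u_1u_2=c\}$. Restrict $u_1$ and $u_2$ along an \'etale local section of this neighborhood. They still generate the ideals of the two branches of the special fiber. So they define, \'etale locally, a smooth morphism $\cW_s\to\{u_1u_2=c\}$.

In particular, the geometric fiber of $\cW$ has a double normal crossing at $p$. Choose $n-1$ functions near $p$ that restrict to \'etale coordinates on the singular locus of the fiber. They make $\cW$ a family of nodal curves over $\bA_S^{n-1}$ near $p$. So $\cW$ is \'etale locally of the form $u_1u_2=\phi$, where $\phi$ is a function on an \'etale neighborhood $D\to\bA_S^{n-1}$ \cite[Tag 0CBY]{St}. The ideal $(\phi)$ defines the image of the critical scheme of this family of curves.

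Computing the critical scheme in the chart of the previous paragraph, we find that $\phi$ restricts on $D_s$ to a unit times $c$. Thus $|\phi|$ takes the same value at any two $V$-points of $D_s$ with the same center above $p$. By (T3), the quotient of the two pull-backs of $\phi$ to $D\times_SD$ is a unit at the corresponding point of the diagonal. Hence, after the smooth base change $D\to S$, the function $\phi$ is a unit times a function $\tau$ on the base. Absorbing the unit into $u_2$, we obtain a smooth morphism $\cW\to\{u_1u_2=\tau\}$.

{\sl The contact order.} Choose a chart $z_1z_2=\theta$ on $X$. On the geometric fiber of $\tilde X$ through $\tilde x$, we have $u_1u_2=0$, and by Theorem \ref{core} the two functions vanish simultaneously only over the node. So, possibly after exchanging them, $u_1$ is a unit times $z_1^m$ on the branch $z_2=0$, for some $m\geq1$.

Take a generic test point of $\tilde X$ centered at $\tilde x$, lying over $s$. Extend it to an \'etale local section of the smooth morphism $\tilde X_s\to X_s$. Then $u_1$ and $u_2$ become functions on the annulus of the node, with constant non-zero product. Their absolute values are therefore monomials. From the reduction of $u_1$ we read off $|u_1|=|z_1|^m$. So $u_1$ vanishes on the branch $z_1=0$, and $u_2$ does not. This gives $|u_2|=|z_2|^{m'}$, and $m'=m$ because the product is constant.

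By (T3), $\nu_i=u_i/z_i^m$ is a unit at $\tilde x$ for $i=1,2$. The product $\nu_1\nu_2=\tau/\theta^m$ is a rational function on $S$. It is a unit there, by faithful flatness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ss}]
Apply Lemma \ref{flat}(c) to the closure of the graph of $f$ in $X\times W'$. This extends $f$ to $X\to W'$. Apply Theorem \ref{core} to the composite $X\to\cH$, with $I_0$ the ideal whose blow-up is $\cA$. Since $\cB$ is normal, it maps to $\cA$. Put
\begin{equation}\label{W}
\cW=W'\times_\cA\cB.
\end{equation}
By Proposition \ref{fan}, $\cW$ is smooth over $\cB$. So it is flat over $S$ with geometrically reduced fibers. It is projective over $W'\times S$ locally on $S$, and hence it is an expansion.

The two morphisms $X\to\cA$, through $W'$ and through $\cB$, lift the same morphism to $\cH$ and agree over $S\uc$. They therefore agree, and define $X\to\cW$. This morphism is pre-deformable by Proposition \ref{predef}.
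\end{proof}

\section{Moduli stack of stable morphisms}

\subsection{Stable morphisms}

Choose an ample line bundle on $W'$ that restricts to $\cO(e)$ on $W\uc$, for some $e>0$. We measure degrees on $W'$ by this line bundle, divided by $e$. Let $\overline M$ be the stack of ordinary stable morphisms to $W'$ of type $\Gamma$. It is proper over $C$, with finite diagonal \cite[Theorem 2.8]{AO}.

Since $\cA$ has affine diagonal, morphisms from $k$-pointed pre-stable curves of genus $g$ to $\cA$ form a quasi-separated algebraic stack, locally of finite type over $C$ \cite[Theorem 1.2]{HR}. Over $C\uc$ it is $\MM_{g,k}\times C\uc$. Composition with $W'\to\cA$ maps $\overline M$ into a quasi-compact open substack $\UU$ of this stack.

The normalization of the closure of $\UU\uc$ in $\UU$ is a base. It carries a curve $\overline\cX$ with a morphism to $\cA$. We apply Theorem \ref{core} to this curve, with $I_0$ the ideal defining $\cA$. We obtain a base $\PP$, a curve $\cX$ over it, a contraction $\varphi:\cX\to\overline\cX$ and a morphism $\cX\to\cB$. We define $\cW$ by (\ref{W}). By construction,
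\begin{equation}\label{proper}
\PP\to\UU\ \text{is proper, has finite diagonal, and is an isomorphism over }C\uc.
\end{equation}

\begin{lemm}\label{descend}
For every $T\to\PP$, lifts $f:\cX_T\to\cW_T$ of $\cX_T\to\cB_T$ correspond bijectively to lifts $\bar f:\overline\cX_T\to W'$ of $\overline\cX_T\to\cA$.
\end{lemm}

\begin{proof}
By (\ref{W}), a lift $f$ is the same as an $\overline\cX_T$-morphism $\cX_T\to\overline\cX_T\times_\cA W'$. The morphism $\varphi$ contracts only trees of rational curves, and only over $C_0$. So $R\varphi_*\cO=\cO$ after every base change. The fibers of $W'\to\cA$ over $\cA_0$ are affine, so $f$ is constant on the fibers of $\varphi$. Hence it factors uniquely through $\varphi$.
\end{proof}

\begin{defi}\label{stable}
A lift $f:\cX_T\to\cW_T$ is stable of degree $b$ if $\bar f$ is an ordinary stable morphism of degree $b$. The stack $\MM(W,\Gamma)$ assigns to a $C$-scheme $T$ the groupoid of pairs consisting of a morphism $T\to\PP$ and a stable lift of degree $b$.
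\end{defi}

\subsection{Proof of Theorem \ref{main}}

As in the proof of Theorem \ref{ss}, $\cW$ is an expansion and is smooth over $\cB$. Assertion (1) is Proposition \ref{predef}.

Stability and the value of the degree are open conditions. So $\MM(W,\Gamma)$ is open in the stack of all lifts. By Lemma \ref{descend},
$$\MM(W,\Gamma)=\PP\times_\UU\overline M .$$
By (\ref{proper}), this stack is proper with finite diagonal over $\overline M$, and hence over $C$. Over $C\uc$ it equals $\overline M$. If $\mathbb Q\subset R$, its finite stabilizers are reduced, so it is Deligne--Mumford. This proves (2).

Finally, $\MM(W,\Gamma)$ is open in the space of sections, relative to $\PP$, of the smooth representable morphism $\cX\times_\cB\cW\to\cX$. Such a space has the obstruction theory $(R\pi_*f\sta T_{\cW/\cB})^\vee$; see \cite[\S6]{BF} and \cite[\S3.1]{AMW}. It is perfect because $T_{\cW/\cB}$ is locally free and $\pi$ is a family of curves. Over $C\uc$, the bundle $T_{\cW/\cB}$ is the pull-back of $T_{W\uc/C\uc}$. This proves (3). \qed

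\section{Some comments}\label{comments}

Theorem \ref{main} extends the properness and the transversality in Li's theorem to all projective degenerations. It does not retain every feature of his construction.

First, Li has a stack that parameterizes expansions alone, and his stability condition is exactly the finiteness of the automorphism group. Our stack $\PP$ records the expansion together with the curve in its fan, as in \cite{Ra1}. It depends on $\Gamma$ and on auxiliary choices. We have not decided whether a definition as economical as Li's exists in general. For the families he considers, our expansions usually have more components than his, and the two moduli stacks need not be isomorphic.

Second, the singularities of $\cW$ are controlled only near the curves. The stack $\PP$ is normal, but we do not claim that it is toroidal. The curves in a special fiber split along double loci with matching contact orders, but we do not derive a numerical degeneration formula from this.

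Lastly, we have not treated the relative theory \cite[Theorem 0.2]{Li}. For an arbitrary singular pair it would be natural to let the radius $|\eps|$ depend on the distance to the singular locus, and it would be interesting to carry this out.

\end{document}
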